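# Interference and broadcast channels have no finite-letter capacity formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the capacity region of the two-user discrete memoryless interference channel has no single-letter or finite-letter characterization with bounded auxiliary alphabets. The same holds for the three-receiver broadcast channel. We also compute a two-dimensional face of the capacity region of one explicit four-receiver broadcast channel and find that it has infinitely many corners. The proofs combine an entropy rigidity theorem for a Latin square of order 11 with the o-minimality of the real exponential field.

## 1. Introduction

Salimi, Liu and Cui [1] derived generalized cut-set bounds for broadcast networks from submodularity. Their bounds recover the fifteen inequalities describing the three-sink combination network, which Grokop and Tse [2] had used to study the general three-receiver broadcast channel. Behind this work lies a central question of network information theory, discussed by Körner [3]. Can the capacity region of a memoryless multi-user channel be described by a finite formula, as $\max I(X;Y)$ describes a single link? We show that it cannot, already for two of the basic models.

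### Previous results

- The interference channel has a limiting multi-letter characterization (Ahlswede [4]). The Han–Kobayashi inner bound [5] is not tight (Nair, Xia and Yazdanpanah [6]).
- For broadcast channels, Marton's inner bound is not tight (Huang, Liu and Liu [7]). For three receivers, coset codes were already known to improve on its natural extension (Padakandla and Pradhan [8]).
- Agarwal [9] ruled out a class of finite-letter formulas for channels *with memory*, and left memoryless networks open.
- Li [10] characterized these capacity regions by first-order formulas whose auxiliary variables have *unbounded* alphabets.
- Wireline network coding is as hard as describing the entropy cone [11]. Related problems are undecidable when the number of variables grows [12, 13], and linear rank cones need not be semialgebraic [14].

None of these results excludes a better finite formula for a memoryless channel with a fixed number of users. To my knowledge, no such impossibility theorem was known.

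### New results

Fix a communication problem and finite input and output alphabets. A **finite-letter formula** is a first-order formula in the transition probabilities and the rates. It may use real constants, $+$, $\times$, $\exp$, $\log$, equations, inequalities, logical connectives, and quantifiers over real variables. It may depend arbitrarily on the alphabet sizes.

A distribution on a fixed finite set is a tuple of reals. The definition therefore covers every region given by mutual informations of finitely many auxiliary variables with cardinality bounds, over any fixed number of channel uses. It allows Markov constraints, algebraic structure on the auxiliaries, unions and intersections over distributions, closures, and convex hulls.

**Theorem 1.** For each of the following problems there are finite alphabets on which no finite-letter formula describes the capacity region:

(a) the two-user discrete memoryless interference channel;

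(b) the three-receiver discrete memoryless broadcast channel with a common message and private messages for receivers 1 and 2.

The reason is that capacity can detect whether a real number is an integer. Throughout, logarithms have base 11, $\eta$ is the binary entropy function, and $\mathcal C$ denotes the capacity region under vanishing average error.

**Theorem 2.** There are explicit interference channels $\mathsf I_p$ and three-receiver broadcast channels $\mathsf B_{a,p}$, for $0<p<1$ and $0<a\le 1/2$, with the following properties. Their alphabets are fixed, and their transition probabilities are polynomials in the parameters. Put

$$f_{\mathsf I}(a,p)=\frac{\sup\{R_1:(R_1,1+a)\in\mathcal C(\mathsf I_p)\}-(1-a)-p^2\log 9}{p^3},$$

$$f_{\mathsf B}(a,p)=\frac{\sup\{R_1:(2-a,R_1,1+a)\in\mathcal C(\mathsf B_{a,p})\}-3}{p^2},$$

where broadcast rates are ordered $(R_0,R_1,R_2)$ and $\sup\emptyset=-\infty$. Each of these functions $f$ satisfies

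$$\liminf_{p\to0}f(a,p)\ge\eta(a)\ \text{ if }1/a\in\mathbb Z,\qquad \limsup_{p\to0}f(a,p)<\eta(a)\ \text{ if }1/a\notin\mathbb Z .$$

*Proof of Theorem 1 from Theorem 2.* Wilkie's theorem [15] says that every subset of $\mathbb R$ definable with parameters in $(\mathbb R,+,\times,<,\exp)$ is a finite union of points and intervals. A finite-letter formula would make $f$ definable. It would then define the set

$$\{a\in(0,\tfrac12]:\ \limsup_{p\to0}f(a,p)\ge\eta(a)\}=\{\tfrac12,\tfrac13,\tfrac14,\dots\},$$

which is not such a union. ∎

In particular, for every $k$, the $k$-letter Han–Kobayashi region is strictly suboptimal for some $\mathsf I_p$. Likewise, every finite-letter outer bound is loose for some $\mathsf I_p$.

With four receivers, the obstruction is visible in a single channel. Let $\psi:[0,1]\to\mathbb R$ satisfy $\psi(0)=0$ and $\psi(1/k)=2^{-k}/k$ for integers $k\ge1$, and be linear between consecutive points $1/k$. Thus

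$$\psi(x)=2^{-k-1}\big((k+2)x-1\big)\qquad\text{for }\tfrac1{k+1}\le x\le\tfrac1k. \tag{1}$$

**Theorem 3.** There is an explicit four-receiver broadcast channel with messages $W_{123},W_{14},W_2,W_4$, indexed by their intended receivers, that has the following property. The cut-set bounds $R_{123}+R_{14}\le3$ and $R_{123}+R_2\le3$ hold, and the face of $\mathcal C$ on which both are tight is

$$\{(R_{123},R_{14},R_2,R_4)=(3-x,\,x,\,x,\,y):\ 0\le x\le1,\ 0\le y\le1-\psi(x)\}.$$

This face has a corner at every $x=1/k$. The set of corners of a definable region is definable, so no finite-letter formula describes even this one region.

**Outline.** We construct a Latin square over which every code with nearly pairwise independent row, column and symbol words has the entropies of a product of repetition codes (Sections 2 and 3). A repetition code has an integer length (Section 4). The channels of Sections 5–7 force near-optimal codes to have this structure, and their rates measure that length.

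## 2. Conventions and a Latin square

Write $\mathbb F=\mathbb Z/11$ and $[n]=\{1,\dots,n\}$. For a word $Z$, let $Z_S$ be its restriction to $S\subseteq[n]$, and let $Z_{<t}=Z_{[t-1]}$.

We consider sequences of instances, each with its own block length $n$. We write $u\approx v$ if $(u-v)/n\to0$, and $u\lesssim v$ if $\limsup (u-v)/n\le0$. An estimate proved for every sequence of subsets $S$ holds uniformly in $S$.

The channel output $[Z]_q$ equals $Z$ with probability $q$ and is an erasure otherwise. All random choices made by a channel are independent. Entropies of channel outputs are always conditioned on these choices. If $W$ is independent of the choices, the chain rule gives

$$qH(Z\mid W)\le H([Z]_q\mid W)\le q\sum_tH(Z_t\mid W). \tag{2}$$

Define $\theta:\mathbb F\to\mathbb F$ by $\theta(d)=-d$ if $d$ is a square, and $\theta(d)=2d$ otherwise. Put

$$u*v=u+\theta(v-u).$$

This is one of the quadratic Latin squares studied by Allsop and Wanless [16]. We verify the properties we need. Since $-1$ and $2$ are nonsquares, both $\theta$ and $d\mapsto\theta(d)-d$ are permutations, so $*$ is a Latin square. Call the permutations $\lambda_u(v)=u*v$ its *rows*. The first three are:

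| $v$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $\lambda_0$ | 0 | 10 | 4 | 8 | 7 | 6 | 1 | 3 | 5 | 2 | 9 |
| $\lambda_1$ | 10 | 1 | 0 | 5 | 9 | 8 | 7 | 2 | 4 | 6 | 3 |
| $\lambda_2$ | 4 | 0 | 2 | 1 | 6 | 10 | 9 | 8 | 3 | 5 | 7 |

**Lemma 4.**

(i) If $u\ne u'$, then $\lambda_{u'}\lambda_u^{-1}$ is an 11-cycle.

(ii) For every $u$ there are $u_1,u_2$ such that $\lambda_{u_2}\lambda_u^{-1}\lambda_{u_1}$ is not a row.

*Proof.* The maps $u\mapsto su+c$, with $s$ a nonzero square, are automorphisms of $*$. They act transitively on points and on unordered pairs. Put $\rho_u=\lambda_u\lambda_0^{-1}$. The table gives
$$\rho_1=(0\ 10\ 1\ 7\ 9\ 3\ 2\ 6\ 8\ 5\ 4),$$
which proves (i).

If (ii) failed for $u=0$, the eleven permutations $\rho_u$ would be closed under composition, and so would be the powers of $\rho_1$. But $\rho_2$ sends $0\mapsto4\mapsto2$, while the only power of $\rho_1$ sending $0$ to $4$ sends $4$ to $5$. ∎

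Let $\Lambda=\{(u,v,u*v)\}\subset\mathbb F^3$. A **Latin word** is a random element $X=(A,B,C)$ of $\Lambda^n$. Any two of its three components determine it. Its **defect** is

$$\Delta(X)=I(A;B)+I(A;C)+I(B;C)=2H(A)+2H(B)+2H(C)-3H(X).$$

The conditional defect $\Delta(X\mid W)$ is defined in the same way. We have $\Delta(X_S)\le\Delta(X)$, and $2H(A)-H(X)=I(A;B)+I(A;C)-I(B;C)$. By symmetry,

$$|2H(Z_S)-H(X_S)|\le\Delta(X)\qquad\text{for }Z\in\{A,B,C\},\ S\subseteq[n]. \tag{3}$$

This also holds conditionally.

**Lemma 5.** If $n=1$ and $\Delta(X)=0$, then $X$ is constant or uniform on $\Lambda$.

*Proof.* If $A$ is constant, then $X$ is constant by (3). Otherwise $A$ takes two values $u\ne u'$. By pairwise independence, both $\lambda_u$ and $\lambda_{u'}$ carry the law of $B$ to the law of $C$. The law of $C$ is therefore invariant under an 11-cycle, so it is uniform. Then (3) gives $H(X)=2$. ∎

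## 3. The rigidity theorem

Two events are *equivalent*, written $\equiv$, if the probability of their symmetric difference tends to zero.

**Theorem 6.** Let $X$ be a sequence of Latin words with $\Delta(X)\approx0$, and put $h(S)=H(B_S)$. Then there are events $K(S)$, for $S\subseteq[n]$, such that uniformly in $S$ and $S'$,

$$\Pr K(S)=h(S)/n+o(1),\qquad K(S\cup S')\equiv K(S)\cup K(S').$$

For a product of repetition codes, one can take $K(S)$ to be the event that a random position is the first of its block and that this block meets $S$. The theorem fails for the addition table of $\mathbb F$, where every linear code gives a word of defect zero.

The proof uses the conditional copies of Zhang and Yeung [17] to test the classical quadrangle condition for group tables. See Gowers and Long [18] for a combinatorial use of that condition.

*Proof.* Let $t$ be uniform on $[n]$ and independent of everything else. All conditional laws below are also conditioned on $t$. Two random laws are *close* on an event if their distance, multiplied by the indicator of that event, tends to zero in probability. The chain rule and Pinsker's inequality give the following fact.

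> (∗) If $Z$ is a word over $\mathbb F$ and $I(Z;V\mid U)\approx0$, then the law of $Z_t$ given $(U,V,Z_{<t})$ is close to its law given $(U,Z_{<t})$.

**Step 1: each symbol is either free or determined.** Applying the chain rule with the positions of $S$ first gives

$$\Delta(X)=\Delta(X_S)+\sum_{i=1}^n\Delta(X_i\mid X_S,X_{<i})+2\sum_{Z\in\{A,B,C\}}\sum_{i=1}^n I(Z_i;X_S,X_{<i}\mid Z_S,Z_{<i}). \tag{4}$$

All terms are nonnegative. Let $\mu_S$ be the law of $X_t$ given $(X_S,X_{<t})$, and let $\Phi(S)$ be the event $H(\mu_S)>1$. By (4), Lemma 5 and compactness, $\mu_S$ is close to uniform on $\Phi(S)$ and close to a point mass off $\Phi(S)$. Hence, using (3),

$$\Pr\Phi(S)=\frac{H(X\mid X_S)}{2n}+o(1)=\frac{h([n])-h(S)}{n}+o(1). \tag{5}$$

The last sum in (4) and Pinsker's inequality also give the following.

> (∗∗) For each component $Z$, the law of $Z_t$ given $(Z_S,Z_{<t})$ is close to uniform on $\Phi(S)$ and close to a point mass off $\Phi(S)$.

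Up to equivalence, $\Phi(S)$ is thus the event that this last law has entropy above $1/2$. In particular it is determined by $(t,Z_S,Z_{<t})$. Moreover, two Latin words of defect $\approx0$ that share a component have equivalent events $\Phi(S)$.

Further conditioning cannot increase expected entropy, so $\Pr(\Phi(S\cup S')\setminus\Phi(S))\to0$. We shall prove that

$$\mathcal E=\big(\Phi(S)\cap\Phi(S')\big)\setminus\Phi(S\cup S')$$

also has probability tending to zero. Then $\Phi(S\cup S')\equiv\Phi(S)\cap\Phi(S')$, and by (5) the events $K(S)=\Phi(\emptyset)\setminus\Phi(S)$ satisfy the theorem.

**Step 2: four coupled words.** Let $B'$ be a conditionally independent copy of $B$ given $(C,B_S)$. Then let $C'$ be a conditionally independent copy of $C$ given $(B,B',C_{S'})$. Complete the resulting pairs to Latin words

$$(A,B,C),\quad(A^1,B',C),\quad(A^2,B,C'),\quad(A^3,B',C').$$

Each has the law of $X$. On $S$ we have $B'=B$, so $A^1=A$ and $A^3=A^2$ there. On $S'$ we have $C'=C$, so $A^2=A$ and $A^3=A^1$ there.

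Write $g=h([n])$. By (3) and $I(B;C)\approx0$,

$$H(B'\mid B,C)=H(B\mid C,B_S)\approx g-h(S).$$

Thus $H(B,B',C)\approx3g-h(S)$. Since $H(B,B')\le2g-h(S)$, it follows that $I(C;B,B')\approx0$. Consequently

$$H(C'\mid B,B',C)=H(C\mid B,B',C_{S'})\approx g-h(S'),$$

and therefore

$$H(B,C,B',C')\approx4g-h(S)-h(S'). \tag{6}$$

We obtain three approximate independences:

$$I(C';B,C,B'\mid C'_{S'})\approx0,\qquad I(B';B,C,C'\mid B'_S)\approx0, \tag{7}$$

$$I(B;A^1,A^2,A^3)\approx0. \tag{8}$$

The first follows from the formula for $H(C'\mid B,B',C)$. The second follows from (6) and $H(B,C,C')\lesssim3g-h(S')$. For (8), the coincidences on $S$ and $S'$ give
$$H(A^1,A^2,A^3)\lesssim3g-h(S)-h(S').$$
The tuple $(A^1,A^2,A^3,B)$ successively determines $C'$, $B'$ and $C$. So (6) gives $H(B\mid A^1,A^2,A^3)\gtrsim g$, which is (8).

**Step 3: on $\mathcal E$, the quadrangle condition often fails.** The permutation

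$$\Pi=\lambda_{A^1_t}\lambda_{A^3_t}^{-1}\lambda_{A^2_t}$$

sends $B_t$ to $C_t$. Let $\mathcal N$ be the event that $\Pi$ is not a row.

Given $X_t=(u,b,c)$, choose $u_1,u_2$ by Lemma 4(ii). Define $\beta,\gamma$ by $u_1*\beta=c$ and $\gamma=u_2*b$. If $(B'_t,C'_t)=(\beta,\gamma)$, then $A^1_t=u_1$ and $A^2_t=u_2$, and $\mathcal N$ occurs. Indeed, a row sending $b$ to $c$ must be $\lambda_u$, and $\Pi=\lambda_u$ would give $\lambda_{A^3_t}=\lambda_{u_2}\lambda_u^{-1}\lambda_{u_1}$.

By (7), (∗) and (∗∗), both of the following laws are close to uniform on $\mathcal E$:

- the law of $B'_t$ given $(B,C,C',B'_{<t})$;
- the law of $C'_t$ given $(B,C,B',C'_{<t})$.

The event $\mathcal E$ and the symbols $\beta,\gamma$ are determined by $(t,B,C)$. Using the two laws in turn gives

$$\Pr(\mathcal E\cap\mathcal N)\ge\Pr(\mathcal E,\ B'_t=\beta,\ C'_t=\gamma)=\Pr(\mathcal E)/121+o(1). \tag{9}$$

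**Step 4: on $\mathcal E$, the quadrangle condition almost always holds.** Let $\mathcal G=(t,A^1,A^2,A^3,B_{<t})$. It determines $\Pi$, $A_{S\cup S'}$ and $A_{<t}$. By (∗∗), $\mathcal E$ is equivalent to an event determined by $\mathcal G$. Since $\mathcal E$ lies outside $\Phi(S\cup S')$, (∗∗) also provides a function of $\mathcal G$ that equals $A_t$ on $\mathcal E$, except with probability $o(1)$.

On the other hand, $\mathcal E$ lies inside $\Phi(\emptyset)$ up to equivalence. By (8), (∗) and (∗∗), the law of $B_t$ given $\mathcal G$ is close to uniform on $\mathcal E$. Now $A_t$ is the index of the row sending $B_t$ to $\Pi(B_t)$. On $\mathcal N$ this is a nonconstant function of $B_t$. So every function of $\mathcal G$ differs from $A_t$ on a part of $\mathcal E$ of probability at least $\Pr(\mathcal E\cap\mathcal N)/11-o(1)$.

Hence $\Pr(\mathcal E\cap\mathcal N)\to0$, and (9) gives $\Pr\mathcal E\to0$. ∎

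## 4. Two consequences

**Lemma 7 (erasures).** If $\Delta(X\mid W)\approx0$, then for every integer $k\ge1$,

$$H(B\mid W)-H([B]_{1/2}\mid W)\gtrsim2^{-k-1}\big((k+2)H(B\mid W)-n\big).$$

*Proof.* We may assume that $W$ is constant. Indeed, both sides are averages over values $w$ of quantities that are $O(n)$. If the inequality failed by $\varepsilon n$, Markov's inequality would give values $w$ with $\Delta(X\mid W=w)\approx0$ for which it fails by $\varepsilon n/2$.

Assign the positions independently and uniformly to cells $D_1,\dots,D_{2r}$. Let $E$ be the union of $r$ cells chosen uniformly at random. Then $E$ is a uniform subset of $[n]$.

Fix the assignment, and let $\kappa$ count the events $K(D_j)$ that occur. By Theorem 6 and $h(D_j)\le|D_j|$,

$$\Pr(\kappa\ge1)=h([n])/n+o(1),\qquad \mathbb E\kappa\le1+o(1).$$

The probability that none of $\kappa$ given cells is chosen is $\binom{2r-\kappa}{r}/\binom{2r}{r}$. This is at least $2^{-\kappa}-\varepsilon_r$, where $\varepsilon_r\to0$ does not depend on $\kappa$. By Theorem 6 again,

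$$\frac{h([n])-\mathbb E\,h(E)}n\ge\mathbb E\big[2^{-\kappa}\mathbf 1_{\kappa\ge1}\big]-\varepsilon_r-o(1).$$

Since $\kappa$ is an integer, convexity gives $2^{-\kappa}\ge2^{-k-1}(k+2-\kappa)$. Substitute this, average over assignments, and let $r\to\infty$. ∎

Now fix $0<a\le1/2$. Let $T$ be a random subset of $[n]$ with indicator word $M$. Call $T$ **$a$-spread given $V$** if

$$\mathbb E|T|\lesssim an\qquad\text{and}\qquad\sum_tH(M_t\mid V)\gtrsim n\eta(a).$$

Put $q_t=\Pr(t\in T\mid V)$. We have $\eta(q)\le\eta(a)+\eta'(a)(q-a)-(q-a)^2/2$ and $\eta'(a)\ge0$. Summing over $t$ shows that an $a$-spread set satisfies

$$\sum_t\mathbb E(q_t-a)^2\approx0,\qquad \mathbb E|T|\approx an. \tag{10}$$

The next lemma extends a simple fact. If a random set contains exactly one position of a repetition block, and contains each position with probability $a$, then the block has length $1/a$.

**Lemma 8 (integrality).** Suppose that $T$ is $a$-spread given $(B,W)$, and that

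$$\Delta(X\mid W)\approx0,\qquad I(T;B\mid W)\approx0,\qquad H(B_T\mid T,W)\approx H(B\mid W)\approx an .$$

Then $1/a$ is an integer.

*Proof.* Fix $\varepsilon>0$ and an integer $N\ge1/(2a\varepsilon^2)$. Given $(X,W)$, draw $T_1,\dots,T_N$ independently from the law of $T$ given $(B,W)$. Put $\Theta=(W,T_1,\dots,T_N)$. Then
$$I(X;\Theta\mid W)\le N\,I(B;T\mid W)\approx0.$$
Therefore, for every $j$,

$$\Delta(X\mid\Theta)\approx0,\qquad H(B_{T_j}\mid\Theta)\approx H(B\mid\Theta)\approx\mathbb E|T_j|\approx an. \tag{11}$$

Give position $t$ the label $\{j:t\in T_j\}\subseteq[N]$. Let $D_J$ be the set of positions with label $J$. Call $J$ *typical* if $\big||J|/N-a\big|\le\varepsilon$, and let $b$ be the number of positions with atypical labels. By (10) and Chebyshev's inequality,
$$\mathbb Eb\lesssim n/(4N\varepsilon^2)\le an/2.$$

Now condition on a value of $\Theta$, and compute $h$ and $\Delta$ under the conditional law. The quantities

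$$\Delta(X),\qquad |T_j|-h(T_j),\qquad h([n])-h(T_j)$$

are nonnegative, and by (11) their averages over $\Theta$ are $\approx0$. The quantity $h([n])-b$ is at most $n$ and has average $\gtrsim an/2$. By Markov's inequality, we can fix values of $\Theta$ for which all the displayed quantities are $\approx0$ and $h([n])-b\ge an/4$.

Apply Theorem 6 to these conditional laws. For each $j$, the events $K(D_J)$ with $J\ni j$ have union equivalent to $K(T_j)$, and $K(T_j)\equiv K([n])$. Their probabilities sum to at most
$$|T_j|/n+o(1)=\Pr K([n])+o(1).$$
So, except with probability $o(1)$, exactly one of them occurs whenever $K([n])$ does.

The events $K(D_J)$ with $J$ atypical have total probability at most
$$b/n+o(1)\le\Pr K([n])-a/4+o(1).$$
Hence there is an outcome at which the nonempty labels $J$ for which $K(D_J)$ occurs are all typical and partition $[N]$. If there are $k$ of them, their average size is $N/k$, so $|1/k-a|\le\varepsilon$. Since $\varepsilon$ was arbitrary and $a>0$, the number $1/a$ is an integer. ∎

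## 5. A broadcast channel with infinitely many corners

We prove Theorem 3. The input consists of $(A,B,C)\in\Lambda$, $G=(G_1,G_2,G_3)\in\mathbb F^3$ and $L\in\mathbb F$. The outputs are

$$Y_1=G+(A,0,0),\quad Y_2=G+(0,B,0),\quad Y_3=G+(0,0,C),\quad Y_4=(L,[A]_{1/2}).$$

The two cut-set bounds are immediate. Any two of $Y_1,Y_2,Y_3$ determine $(X,G)$.

**Converse.** Take codes approaching the rates $(3-x,x,x,y)$, and put $W=W_{123}$. Fano's inequality gives

$$H(Y_i\mid W)\lesssim xn\quad(i=1,2,3),\qquad H(X,G\mid W)=H(Y_1,Y_2\mid W)\gtrsim2xn .$$

Hence $I(Y_i;Y_j\mid W)\approx0$ for distinct $i,j\le3$. Each component of $G$ appears in two of these outputs, so $H(G\mid W)\approx0$.

It follows that $A$, $B$ and $C$ each have conditional entropy $\approx xn$, and that $H(X\mid W)\approx2xn$. Thus $x\le1$ and $\Delta(X\mid W)\approx0$. Fano's inequality at receiver 4, together with (3), Lemma 7 and (1), gives

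$$(x+y)n\lesssim H(Y_4\mid W)\lesssim n+H([B]_{1/2}\mid W)\lesssim(1+x-\psi(x))\,n .$$

For $x=0$ the last step is trivial. So $y\le1-\psi(x)$.

**Achievability.** Let $x=1/k$, and divide time into blocks of length $k$. In each block, keep $A$ and $B$ constant. Let $A$ carry one symbol of $W_{14}$ and $B$ one symbol of $W_2$. Let $G$ carry $3k-1$ symbols of $W_{123}$, subject only to $G_1+G_2+G_3=0$ in the first position.

By adding its three outputs in the first position, each of receivers 1, 2, 3 learns its component of $X$. It then recovers $G$ throughout the block.

Receiver 4 misses the value of $A$ in a block with probability $2^{-k}$. Over many blocks, $2^{-k}+\varepsilon$ random linear parity checks per block, sent on $L$, let it recover all these values. The rest of $L$ carries $W_4$. This achieves $y=1-2^{-k}/k$. Time sharing and closure give the whole face. ∎

## 6. The three-receiver broadcast channel

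Let $\langle P;Z\rangle$ be a channel output that shows $P$ or $P+Z$ according to a fair coin, and also shows the coin. Applying (2) to $P$ and to $P+Z$ gives

$$H(Z\mid W)\le H(P\mid W)+H(P+Z\mid W)\le4H(\langle P;Z\rangle\mid W). \tag{12}$$

**The channel $\mathsf B_{a,p}$.** The input consists of

$$(A,B,C)\in\Lambda,\quad M\in\{0,1\}\subset\mathbb F,\quad G=(G_1,G_2)\in\mathbb F^2,\quad P\in\mathbb F^2,\quad Q,U,L\in\mathbb F .$$

Put $V=A$ if $M=1$, and $V=U$ if $M=0$. The outputs are

$$\begin{aligned}
Y_1&=\big([G_1]_{1-a},\ G_2,\ V,\ \langle P;(A,M)\rangle,\ [M]_{p^2}\big),\\
Y_2&=\big(B+G_1,\ G_2,\ \langle Q;G_1\rangle\big),\\
Y_3&=\big(C+G_1,\ M+G_2,\ [L]_p\big).
\end{aligned}$$

All receivers want $W_0$. Receivers 1 and 2 also want $W_1$ and $W_2$, respectively.

### Achievability when $a=1/k$

We use standard superposition coding [19]. Suppose the input on a block is a function of independent variables $U_0,U_1,U_2$. Then independent random codebooks and successive decoding achieve, per block, the rates

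$$\min_i I(U_0;Y_i),\qquad I(U_1;Y_1\mid U_0),\qquad I(U_2;Y_2\mid U_0).$$

Take a block of length $n=k\lceil1/p\rceil$, divided into groups of $k$ positions. Let $X$ be constant on each group, with independent uniform values in $\Lambda$. Choose one uniform $j\in[k]$, and set $M=1$ exactly at the $j$th position of every group. Let all other inputs be independent and uniform. Put

$$U_0=(G,L),\qquad U_1=(A,M,U,P),\qquad U_2=(B,Q).$$

Direct computation gives

$$I(U_0;Y_1)=I(U_0;Y_2)=(2-a)n,\qquad I(U_2;Y_2\mid U_0)=(1+a)n,$$

$$I(U_0;Y_3)=(2+p-a)n-\log k\ge(2-a)n .$$

Given $M$, the pair $(V,\langle P;(A,M)\rangle)$ is uniform on $\mathbb F^{3n}$. Counting only the erasure patterns that reveal exactly one symbol of $M$, we get

$$I(U_1;Y_1\mid U_0)=3n+H([M]_{p^2})\ge3n+np^2(1-p^2)^{n-1}\eta(a).$$

Since $np^2\to0$, this proves $\liminf f_{\mathsf B}\ge\eta(a)$.

### Converse

Suppose $\limsup f_{\mathsf B}\ge\eta(a)$. Along a sequence $p\to0$, choose codes whose rates are within $o(p^2)$ of $(2-a,\ 3+p^2\eta(a),\ 1+a)$ and whose Fano error terms are $o(p^2n)$. Put $W=W_0$ and $T=\{t:M_t=1\}$. We check the hypotheses of Lemma 8.

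**Receivers 1 and 2 force independence.** We have $H(Y_2)\le3n$ and $R_0+R_2=3-o(p^2)$. Hence $H(Y_2\mid W,W_2)=o(p^2n)$, and (12) gives

$$H(B,G\mid W,W_2)=o(p^2n). \tag{13}$$

Similarly, $H(Y_1)\lesssim(5-a)n\approx(R_0+R_1)n$. By (2) and (12), $H(A,M,G\mid W,W_1)\approx0$. Since the messages are independent, $I(A,M,G;B,G\mid W)\approx0$. In particular,

$$H(G\mid W)\approx0,\qquad I(A,M;B\mid W)\approx0. \tag{14}$$

**The private rates give lower bounds.** From $nR_i\lesssim H(Y_i\mid W)$ and (14),

$$H(V\mid W)\approx n,\qquad H(B\mid W)\gtrsim an. \tag{15}$$

At the finer scale, (13) and (2) give

$$nR_1\le H(Y_1\mid W,W_2)+o(p^2n)\le3n+p^2\sum_tH(M_t\mid B,W)+o(p^2n).$$

Therefore

$$\sum_tH(M_t\mid B,W)\gtrsim n\eta(a). \tag{16}$$

**Receiver 3 gives upper bounds.** We have $H(Y_3\mid W)\lesssim2n-nR_0\approx an$. By (14),

$$an\gtrsim H(C,M\mid W)\ge H(M\mid W)+H(C\mid A,M,W)\approx H(M\mid W)+H(B\mid W).$$

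With (15), this yields $H(M\mid W)\approx0$ and $H(B\mid W)\approx H(C\mid W)\approx an$. Also,
$$H(A\mid W)\approx H(A\mid B,W)\le H(C\mid W).$$
Since $H(V\mid W)\le H(M\mid W)+H(A_T\mid T,W)+n-\mathbb E|T|$, (15) gives

$$\mathbb E|T|\lesssim H(A_T\mid T,W)\le H(A\mid W)\lesssim an. \tag{17}$$

**Conclusion.** By (16) and (17), $T$ is $a$-spread given $(B,W)$. By (10), every term of (17) is then $\approx an$. Thus $H(X\mid W)\approx2an$ and $\Delta(X\mid W)\approx0$.

Since $H(T\mid W)\approx0$, we also have $I(T;B\mid W)\approx0$ and $\Delta(X\mid T,W)\approx0$. By (3), the latter gives
$$H(B_T\mid T,W)\approx H(A_T\mid T,W)\approx an.$$
Lemma 8 shows that $1/a$ is an integer. This proves Theorem 2 for $\mathsf B_{a,p}$. ∎

## 7. The two-user interference channel

With only two receivers, we cannot assign one receiver to each of $A,B,C$. Instead, sender 1 chooses which component is tested at each position. Its choices can be correlated arbitrarily across time. The next lemma shows that such a test still forces a small defect.

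### Testing at random

Let $\mathcal M=\{0,\mathsf A,\mathsf B,\mathsf C,1\}$ be the lattice with three atoms $\mathsf A,\mathsf B,\mathsf C$, any two of which have meet $0$ and join $1$. For $z\in\mathcal M^n$, let $X(z)$ reveal at position $t$ nothing if $z_t=0$, the named component if $z_t$ is an atom, and all of $X_t$ if $z_t=1$. Let $\pi=(4/9,3/9,2/9)$, a distribution on the atoms.

**Lemma 9.** Let $\sigma$ be a random word of atoms, independent of the Latin word $X$, with $\sum_t\|\mathrm{law}(\sigma_t)-\pi\|_1\approx0$. Then
$$H(X(\sigma)\mid\sigma)\gtrsim H(X)/2.$$
If the two sides are $\approx$, then $\Delta(X)\approx0$.

*Proof.* Put $\delta=\sum_t\Delta(X_t\mid X_{<t})$. For a single Latin symbol,

$$\tfrac49H(A)+\tfrac39H(B)+\tfrac29H(C)-\tfrac12H(X)=\tfrac5{18}I(A;B)+\tfrac3{18}I(A;C)+\tfrac1{18}I(B;C).$$

For every fixed $z$, the chain rule gives

$$H(X(z))\ge\sum_tH(X_t(z_t)\mid X_{<t}). \tag{18}$$

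Averaging over $z=\sigma$ gives $H(X(\sigma)\mid\sigma)\gtrsim H(X)/2+\delta/18$. This proves the first claim.

Now assume $H(X(\sigma)\mid\sigma)\approx H(X)/2$, so that $\delta\approx0$. Let $r(0)=0$, $r(1)=1$, and $r=1/2$ on atoms. Define

$$e(z)=H(X(z))-\sum_tr(z_t)H(X_t\mid X_{<t}).$$

This function has four properties.

1. It is submodular on $\mathcal M^n$. Indeed, $r$ is modular, $X(z\vee z')$ carries the same information as $(X(z),X(z'))$, and $X(z\wedge z')$ is a function of each of these two variables.
2. We have $e(z)\ge-\delta/2$ for every $z$, by (18) and (3).
3. We have $\mathbb E\,e(\sigma)\approx0$.
4. Changing one coordinate of $z$ changes $e(z)$ by at most 4.

By properties 1 and 2, both $e(z\vee z')$ and $e(z\wedge z')$ are at most $e(z)+e(z')+\delta/2$. A *lattice polynomial* is an expression built from $\vee$ and $\wedge$. By induction and property 3, every fixed lattice polynomial $\Psi$ in independent copies of $\sigma$ satisfies

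$$\mathbb E\,e\big(\Psi(\sigma^1,\dots,\sigma^N)\big)\lesssim0. \tag{19}$$

Call a random element of $\mathcal M$ *obtainable* if its law is a limit of laws of lattice polynomials in independent $\pi$-distributed atoms. Obtainable elements are closed under limits in law, and under lattice polynomials in independent arguments. We show that each constant atom is obtainable, using two operations on an obtainable $z$ that never equals $1$.

*Selection.* Suppose an atom $\mathsf Z$ is a more likely value of $z$ than either other atom. Choose $\tau$ below its probability and above the other two probabilities. For independent copies $z_1,\dots,z_N$, consider

$$\bigvee_{|J|=\lceil\tau N\rceil}\ \bigwedge_{i\in J}z_i .$$

This is the join of the atoms that occur at least $\tau N$ times. It equals $\mathsf Z$ with probability tending to 1, so $\mathsf Z$ is obtainable. This polynomial is the lattice form of the operation $S^{(r)}$ used to combine cuts in [1].

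*Deletion.* Suppose the constant atom $\mathsf Z$ is obtainable. Take fresh independent $\pi$-distributed atoms $s_1,\dots,s_N$, and put

$$\chi=\bigwedge_{|J|>N/2}\ \bigvee_{i\in J}\big((z\vee\mathsf Z)\wedge s_i\big).$$

With probability tending to 1, each atom occurs among the $s_i$ fewer than $N/2$ times. On that event, $\chi=0$ if $z=\mathsf Z$, and $\chi=1$ if $z$ is another atom. So $z\wedge\chi$ replaces the value $\mathsf Z$ by $0$ and leaves the other values of $z$ unchanged.

Starting from $\pi$, select $\mathsf A$ and delete it. Then select $\mathsf B$ and delete it. Finally select $\mathsf C$. All three atoms are thus obtainable.

For each atom $\mathsf Z$ and each $\varepsilon>0$, some fixed $\Psi(\sigma^1,\dots,\sigma^N)$ therefore differs from $(\mathsf Z,\dots,\mathsf Z)$ in $\lesssim\varepsilon n$ positions on average. By (19) and property 4, $e(\mathsf Z,\dots,\mathsf Z)\lesssim4\varepsilon n$. Since $\varepsilon$ is arbitrary, each of $H(A),H(B),H(C)$ is $\lesssim H(X)/2$. Hence $\Delta(X)\approx0$. ∎

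### The channel $\mathsf I_p$

Sender 1 inputs $(\sigma,M,P)\in[9]\times\{0,1\}\times\mathbb F$. Sender 2 inputs $X=(A,B,C)\in\Lambda$ and $U\in\mathbb F$. Define

$$(F,F')=\begin{cases}(A,B)&\text{if }\sigma\in\{1,2,3,4\},\\(B,C)&\text{if }\sigma\in\{5,6,7\},\\(C,A)&\text{if }\sigma\in\{8,9\},\end{cases}\qquad V=\begin{cases}F'&\text{if }M=1,\\U&\text{if }M=0.\end{cases}$$

The outputs are

$$Y_1=\big(P+F,\ [\sigma]_{p^2},\ [M]_{p^3}\big),\qquad Y_2=(\sigma,M,F,V).$$

Write $s=(\sigma,M)$. For independent inputs on a block of length $n$, let $I_i$ be the mutual information between the input of sender $i$ and $Y_i$. Then

$$I_1\le n-H(F\mid s)+H([\sigma]_{p^2},[M]_{p^3}),\qquad I_2=H(F\mid s)+H(V\mid F,s). \tag{20}$$

The first relation is an equality when $P$ is uniform and independent of $s$.

### Achievability when $a=1/k$

Independent random codebooks achieve $(I_1/n,I_2/n)$ [4, 19]. Take $n=k$. Let $\sigma$ and $X$ be constant on the block, with uniform values. Let $M$ have a single 1 at a uniform position, and let $P$ and $U$ be uniform. Make all these choices independently.

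Then $H(F\mid s)=1$ and $H(V\mid F,s)=k$, so $R_2=1+a$. Counting the erasure patterns that reveal exactly one symbol gives

$$R_1\ge1-a+p^2(1-p^2)^{k-1}\log9+p^3(1-p^3)^{k-1}\eta(a).$$

Hence $f_{\mathsf I}(a,p)\ge\eta(a)-O(p)$.

### Converse

Suppose $\limsup f_{\mathsf I}\ge\eta(a)$. By Fano's inequality, along a sequence $p\to0$ there are independent block inputs with

$$I_1/n\ge1-a+p^2\log9+p^3\eta(a)-o(p^3),\qquad I_2/n\ge1+a-o(p^3). \tag{21}$$

Adding these and using (20) and (2) gives

$$\Big[n-H(V\mid F,s)\Big]+p^2\Big[n\log9-\sum_tH(\sigma_t)\Big]+p^3\Big[n\eta(a)-\sum_tH(M_t)\Big]\le o(p^3n).$$

The first two brackets are nonnegative, and the third has absolute value at most $n$. Therefore

$$H(V\mid F,s)\approx n,\qquad\sum_tH(\sigma_t)\approx n\log9,\qquad\sum_tH(M_t)\gtrsim n\eta(a). \tag{22}$$

Relations (20) and (21) also give $H(F\mid s)\approx an$.

By (22) and Pinsker's inequality, the marginals of $\sigma$ are on average nearly uniform. The component selected as $F$ thus has marginal law close to $\pi$. Since the senders are independent, Lemma 9 applies and gives $H(X)\lesssim2H(F\mid s)$.

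Put $T=\{t:M_t=1\}$. We have $H(V\mid F,s)\le H(X_T\mid F,s)+n-\mathbb E|T|$. With (22), this gives

$$\mathbb E|T|\lesssim H(X_T\mid F,s)\le H(X)-H(F\mid s)\lesssim H(F\mid s)\approx an. \tag{23}$$

The set $T$ is independent of $X$, so (22) and (23) show that it is $a$-spread given $B$. By (10), every term of (23) is then $\approx an$. In particular $H(X)\approx2H(F\mid s)$. Lemma 9 gives $\Delta(X)\approx0$, and (3) gives $H(B)\approx an$.

It remains to estimate $H(B_T\mid T)$. Fix a value of $s$. Apply (3) to single symbols and (4) to the word $X_T$, obtaining

$$H(F_T)\ge\sum_{t\in T}H(F_t\mid X_{T\cap[t-1]})\ge\tfrac12\big(H(X_T)-\Delta(X)\big).$$

By (3) again,
$$H(X_T\mid F)\le H(X_T)-H(F_T)\le H(B_T)+\Delta(X).$$
Averaging over $s$ gives $H(B_T\mid T)\gtrsim H(X_T\mid F,s)\approx an$. Since also $H(B_T\mid T)\le H(B)\approx an$, all hypotheses of Lemma 8 hold with $W$ constant. Hence $1/a$ is an integer.

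This completes the proofs of Theorems 2 and 1. ∎

## 8. Scope

The theorems rule out exact formulas with bounded auxiliary alphabets. They are consistent with the unbounded-alphabet formulas of [10], and they do not rule out algorithms that approximate capacity. Our broadcast examples contain erasures and a fixed nonlinear operation, so they are not combination networks. The arguments do not settle the two-receiver broadcast channel or the Gaussian interference channel.
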